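\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mgn}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\Mb}[1]{\overline{\mathcal{M}}_{#1}}
\newcommand{\Mo}[1]{\mathcal{M}_{#1}}
\newcommand{\Mns}[1]{\mathcal{M}^{ns}_{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\QZ}{\mathbb{Q}/\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{The fourth integral cohomology group of $\mgn$\\
and relations with the Chow group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fourth cohomology group with integer coefficients of the
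stack $\mgn$ is generated by algebraic cycles, for all $g$ and $n$. In positive
genus its torsion is $\Z/24$, with an extra summand $\Z/2$ for unmarked curves
of even genus, and it coincides with the torsion of the codimension two Chow
group. For $g\geq 6$ we give a tautological basis modulo torsion.
\end{abstract}

\section{Introduction}

Let $\mgn$ denote the stack of complex stable curves of genus $g$ with $n$
markings.

Extending work of D. Edidin \cite{Ed}, M. Polito proved in \cite{Po} that
$H^4(\mgn,\Q)$ is tautological for $g\geq 8$, and gave a basis of the
tautological group for $g\geq 6$. The restriction $g\geq 8$ was removed by
S. Canning, H. Larson and S. Payne \cite{CLP}.

We strengthen these results by passing to integer coefficients. For all $g$ and
$n$, every class in $H^4(\mgn,\Z)$ is the class of an integral cycle. In
particular the integral Hodge conjecture holds for $\mgn$ in codimension two.
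For $g\geq 1$ we obtain
$$
H^4(\mgn,\Z)\cong
\begin{cases}
\Z^{b_4}\oplus\Z/24\oplus\Z/2 & \text{if $n=0$ and $g$ is even,}\\
\Z^{b_4}\oplus\Z/24 & \text{otherwise,}
\end{cases}
$$
where $b_4$ is the Betti number and $\Z/24$ is generated by
$\lambda_1^2-2\lambda_2$. This also determines $H_3(\mgn,\Z)$ and the torsion
of $CH^2(\mgn)$. In the range $g\geq 6$ of Polito's rational basis we give an
integral one. The precise statements are Theorems \ref{main} and \ref{basis}.

With integer coefficients, $H^2$ is known by \cite{AC1} and \cite{FV}, and the
torsion of $H^3$, which is the Brauer group, is studied in \cite{BI}. In degree
$4$, the closest results are the integral Chow rings of some individual stacks
of low genus, such as $\Mb{2}$ (E. Larson \cite{La}) and $\Mb{2,1}$
(A. Di Lorenzo, M. Pernice and A. Vistoli \cite{DPV}). Both of our torsion
summands can already be seen in Larson's ring.

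For $g\geq 6$ we use the stratification argument of Edidin and Polito, together
with the integral computations of \cite{Eb} and \cite{GMT} for the stable
mapping class group. For $g\leq 5$ we first reduce to four markings, by an
integral version of an argument in \cite{CLP}. We then compare $\mgn$ with
classical parameter spaces of curves, and show that only cuspidal curves
obstruct the extension of a torsion class to them. The idea of admitting cusps
comes from \cite{La} and \cite{DPV}.

\section{Stable graphs and integral tautological classes}\label{notation}

Our stacks are quotients of quasi-projective varieties by linear groups. Their
cohomology and Chow groups are the equivariant ones \cite{EG}, with integer
coefficients unless otherwise specified. For a smooth stack these agree, in any
bounded range of degrees, with those of a smooth variety. The usual exact
sequences and mixed Hodge theory therefore apply. A class is {\bf algebraic} if
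it is the class of a cycle with integer coefficients.

Let $P$ be a set of markings with $2g-2+|P|>0$, and put $X=\Mb{g,P}$. For a
stable graph $\Gamma$, let
$$
\xi_\Gamma:[\Mb{\Gamma}/\Aut\Gamma]\longrightarrow X
$$
be the normalization of the closed stratum $\Delta_\Gamma$. Adapting the
notation of \cite{Po}, we write $p|\delta_\Gamma=\xi_{\Gamma*}(p)$ and
$\delta_\Gamma=1|\delta_\Gamma$. The graphs with one edge are $\Gamma_{irr}$
and the separating graphs $\Gamma_{a,A}$; their two unmarked half-edges are
called $s$ and $t$. The $\lambda_i$ are the Chern classes of the Hodge bundle.

We shall use the following results.

\begin{enumerate}
\item[(K1)] (\cite{AC1}, \cite{AC2}, \cite{FV}) One has $H^1(X)=0$,
$H^2(X)=\Pic X$ and $H^3(X,\Q)=0$. The group $\Pic\Mo{g,P}$ is zero for $g=0$.
For $g=1$ it is $\Z/12$, generated by $\lambda_1$. For $g\geq 2$ it is
generated by $\lambda_1$ and the $\psi_i$, with the single relation
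$10\lambda_1=0$ if $g=2$ and no relations if $g\geq 3$. On $X$ one has
$12\lambda_1=\delta_{irr}$ in genus $1$, and
$10\lambda_1=\delta_{irr}+2\sum\delta_{1,A}$ in genus $2$.

\item[(K2)] (\cite{CLP}, Theorem 1.5) $H^4(X,\Q)$ is spanned by tautological
classes.

\item[(K3)] (\cite{Mu}) The class $c=\lambda_1^2-2\lambda_2$ is torsion in
$CH^2(X)$.
\end{enumerate}

By (K1), the Bockstein map identifies $H^3(X,\QZ)$ with the torsion subgroup
of $H^4(X)$.

We call $(g,P)$ {\bf exceptional} if $P=\emptyset$ and $g$ is even. The
one-edge graphs with a nontrivial automorphism are $\Gamma_{irr}$ and, in the
exceptional case, $\Gamma_{g/2,\emptyset}$. For these, let $\varepsilon$ be the
first Chern class of the sign character of $\Aut\Gamma=\Z/2$, and set
$$
\eta_{irr}=\varepsilon|\delta_{irr},\qquad
\eta=\varepsilon|\delta_{g/2,\emptyset}.
$$
In the non-exceptional case we put $\eta=0$. Both classes are killed by $2$ in
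$CH^2(X)$.

For $g\geq 1$, let $\tau:\Mb{1,1}\to X$ attach a variable elliptic tail to a
fixed stable curve; if $X=\Mb{1,1}$, let $\tau$ be the identity. Its homotopy
class does not depend on the fixed curve. Since $\Mb{1,1}$ is the weighted
projective stack with weights $4$ and $6$, the group $H^4(\Mb{1,1})$ is $\Z/24$,
generated by $\lambda_1^2$.

\begin{lemma}\label{tails}
One has $\tau^*c=\lambda_1^2$, $\tau^*\eta_{irr}=12\lambda_1^2$ and
$\tau^*\eta=0$.
\end{lemma}

\begin{proof}
Take the fixed curve to be smooth. The Hodge bundle pulls back to the sum of
the Hodge line bundle and a trivial bundle, which gives the first formula.

The map $\tau$ is transverse to $\xi_{irr}$, and their fiber product is the
nodal point $B\mu_2$ of $\Mb{1,1}$. The involution exchanges the branches of
the node and acts by $-1$ on the Hodge line. So $\varepsilon$ restricts to
$\lambda_1$, and $\tau^*\eta_{irr}=\lambda_1\delta_{irr}=12\lambda_1^2$.

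In the exceptional case with $g>2$, the image of $\tau$ misses
$\Delta_{g/2,\emptyset}$. For $g=2$ this divisor is smooth, and $\eta$
restricts on it to $\varepsilon$ times the normal class. The map $\tau$ factors
through the double cover on which $\varepsilon$ vanishes.
\end{proof}

\section{Essential integral classes}\label{essential}

In this section $g\geq 6$. Let $\mu$ be the pull-back to $X$ of
$c_2(\pi_*\omega_\pi^{\otimes 2})$, where $\pi$ is the universal curve over
$\Mb{g}$. Let $H(a,A)$ be the two-edge graph in which a vertex of genus $a$,
carrying a loop and the markings $A$, is joined to a vertex of genus $g-a-1$.
A {\bf rational chain} is a two-edge tree whose vertices have, in order, genera
$g,0,0$.

\begin{definition}
The {\bf essential integral classes} are the following.
\begin{enumerate}
\item {\bf Interior classes:} $\lambda_2$, $\mu$, $\lambda_1\psi_i$, and the
quadratic monomials in the $\psi_i$, for $i\in P$.

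\item {\bf Mixed boundary classes.} Let $\Gamma$ have one edge. If
$\Aut\Gamma$ is trivial, take $\lambda_1(v)|\delta_\Gamma$ for each vertex $v$
of genus at least $1$, where $\lambda_1(v)$ is the Hodge class of that vertex.
Take also $\psi_h|\delta_\Gamma$ for each half-edge $h$, marked or not, at a
vertex of genus at least $2$. If $\Aut\Gamma=\Z/2$, take
$\lambda_1|\delta_\Gamma$, $(\psi_s+\psi_t)|\delta_\Gamma$ and
$\psi_i|\delta_\Gamma$ for $i\in P$. Here $\lambda_1$ is pulled back from $X$,
and $\psi_s+\psi_t$ is the conormal class.

\item {\bf Pure boundary classes.} Take $\delta_\Gamma$ for each two-edge graph
other than the $H(0,A)$, the $H(1,A)$ and the rational chains. For each
$A\subset P$ with $|A|\geq 3$, take the classes $x|\delta_{0,A}$, where $x$ runs
through a basis of the free group $\Pic\Mb{0,A\cup\{s\}}$.
\end{enumerate}
\end{definition}

\section{Classes supported on divisors}\label{supports}

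Let $Y$ be a smooth stack, $D\subset Y$ a nowhere dense closed substack, and
$U=Y\setminus D$. Let $D_1$ be the union of the divisorial components of $D$.
The other components contribute nothing to $H^3_D$, and only those of
codimension two contribute to $H^4_D$, through their fundamental classes.
Choose a smooth dense open substack $D^\circ$ of $D_1$. For any coefficient
group $R$, the Thom isomorphism gives an exact sequence
\begin{multline}\label{gysin}
0\to H^3_{D_1}(Y,R)\to H^1(D^\circ,R)\xrightarrow{\ res\ }\bigoplus R\\
\to H^4_{D_1}(Y,R)\to H^2(D^\circ,R),
\end{multline}
where the sum is over the components of $D_1\setminus D^\circ$ of codimension
two in $Y$. Thus an element of $H^3_D(Y,R)$ is a collection of characters on
the divisorial components, with total residue zero along each locus of
codimension two.

We call $Y$ {\bf saturated} if every class in $H^4(Y)$ with a positive
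algebraic multiple is algebraic.

\begin{lemma}\label{general}
\begin{enumerate}
\item[(a)] A class in $H^2(Y)$ with a positive algebraic multiple is algebraic.
\item[(b)] If $Y$ is saturated and $D$ has codimension at least two, then $U$
is saturated.
\item[(c)] The group $H^4_D(Y)$ is generated by cycles supported on $D$ if
$H^2(D^\circ)$ is algebraic. The same holds if $H^4(Y,\Q)$ and $H^3(U,\Q)$ are
pure of type $(2,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $m\alpha=c_1(L)$, the Kummer sequence gives $L=M^{\otimes m}$. Then
$\alpha-c_1(M)$ is torsion, so it is the class of a line bundle with finite
monodromy.

(b) The group $H^5_D(Y)$ embeds in $H^1$ of the smooth part of the codimension
two components of $D$, so it is torsion-free. Hence a class $\alpha\in H^4(U)$
with $m\alpha$ algebraic extends to some $\tilde\alpha\in H^4(Y)$. Since
$H^4_D(Y)$ is generated by cycles, $m\tilde\alpha$ is algebraic, and therefore
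so is $\tilde\alpha$.

(c) By (\ref{gysin}), it suffices that the image of $H^4_{D_1}(Y)$ in
$H^2(D^\circ)$ be algebraic. Under the second hypothesis $H^4_D(Y,\Q)$ is pure
of type $(2,2)$, so this image is rationally of type $(1,1)$. Apply the
Lefschetz theorem on a smooth compactification, and then (a).
\end{proof}

Let $S\subset X$ be the union of all the separating divisors $\Delta_{a,A}$,
and put $\Mns{g,P}=X\setminus S$.

\begin{lemma}\label{separating}
Let $g\geq 1$.
\begin{enumerate}
\item[(a)] Every open substack of $X$ that contains $\Mo{g,P}$ and meets
$\Delta_{irr}$ is simply connected.
\item[(b)] $H^3_S(X,\QZ)$ vanishes in the non-exceptional case. In the
exceptional case it is $\Z/2$, and its generator maps to $\eta$.
\item[(c)] $H^2(\Mns{g,P})$ is algebraic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The pure mapping class group is generated by Dehn twists about
non-separating curves \cite{FM}. These are conjugate to a small loop around
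$\Delta_{irr}$.

(b) Take $S^\circ$ to be the locus of curves with exactly one separating node.
Its components are the stacks
$$
[\Mns{a,A\cup\{s\}}\times\Mns{g-a,A^c\cup\{t\}}/\Aut\Gamma_{a,A}],
$$
where $\mathcal{M}^{ns}$ means the locus of smooth curves in genus $0$. By (a),
the only characters are the sign character on $\Delta_{g/2,\emptyset}$ in the
exceptional case, and characters $\chi_A$ pulled back from the factors
$\Mo{0,A\cup\{s\}}$. The first has no residues, and its Bockstein pushes
forward to $\eta$.

A boundary divisor of $\Mb{0,A\cup\{s\}}$ splits off a subset $B\subsetneq A$.
It defines a stratum of $X$ through which exactly two branches of $S$ pass,
namely $\Delta_{0,A}$ and $\Delta_{0,B}$. On the second branch it is the genus
$g$ factor that degenerates, so $\chi_B$ has no residue there. If the total
residue vanishes, $\chi_A$ has no residue either. Then $\chi_A$ extends to the
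simply connected variety $\Mb{0,A\cup\{s\}}$, and so it is zero.

(c) By (b), $H^3_S(X,\Q)=0$, so $H^2(X,\Q)$ surjects onto $H^2(\Mns{g,P},\Q)$.
Apply (K1) and Lemma \ref{general}(a).
\end{proof}

\section{Generators and torsion of the cohomology group}\label{generators}

\begin{theorem}\label{main}
For all $g$ and $P$, the cycle map
$$
CH^2(\Mb{g,P})\longrightarrow H^4(\Mb{g,P},\Z)
$$
is surjective, and is an isomorphism on torsion subgroups. The torsion is zero
for $g=0$. For $g\geq 1$ it is $\Z/24$, generated by $\lambda_1^2-2\lambda_2$,
unless $P=\emptyset$ and $g$ is even. In that case it is $\Z/24\oplus\Z/2$,
generated by $\lambda_1^2-2\lambda_2$ and $\eta$.
\end{theorem}

\begin{theorem}\label{basis}
For $g\geq 6$, the essential integral classes form a $\Z$-basis of
$H^4(\Mb{g,P},\Z)$ modulo torsion.
\end{theorem}

Theorem \ref{main} will follow from two assertions, for $g\geq 1$:
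\begin{enumerate}
\item[(A)] $H^4(X)$ is algebraic.
\item[(B)] The torsion classes in $H^4(X)$ killed by $\tau^*$ are $0$ and
$\eta$, and $\eta\neq 0$ in the exceptional case.
\end{enumerate}
We prove them for $g\geq 6$ in Proposition \ref{high}. Proposition
\ref{markings} then leaves finitely many cases, which are treated in section
\ref{low}.

\begin{proposition}\label{high}
For $g\geq 6$, assertions (A) and (B) and Theorem \ref{basis} hold.
\end{proposition}

\begin{proof}
{\it The open part.} Let $E$ be the plus construction on the classifying space
of the stable mapping class group. It is an infinite loop space, and its
rational cohomology is polynomial on the primitive classes $\kappa_i$
\cite{MW}. It is simply connected, with $\pi_2=\Z$ and $\pi_3=\Z/24$ \cite{Eb},
and $H^2(E)=\Z\lambda_1$. The largest divisor of $\kappa_2$ in $H^4(E)$ modulo
torsion is $2$ (\cite{GMT}, Theorem 1.1).

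The Madsen--Tillmann map and the classes $\psi_i$ give a map
$$
\Mo{g,P}\longrightarrow E\times(\mathbb{CP}^\infty)^P.
$$
It is an isomorphism on $H_d$ for $3d\leq 2g-2$, and is surjective for
$3d\leq 2g$. Indeed, on the homotopy fibers over $(\mathbb{CP}^\infty)^P$ this
is Harer stability in the range of \cite{Bo} and \cite{RW}. For $g\geq 6$ we get
an isomorphism for $d\leq 3$ and a surjection for $d=4$. Hence
$H^3(\Mo{g,P})=0$, and
$$
\Lambda=H^4(E\times(\mathbb{CP}^\infty)^P)
$$
embeds in $H^4(\Mo{g,P})$ with torsion-free cokernel. By (K2), the image of
$H^4(X)$ therefore lies in $\Lambda$.

Rationally $\lambda_2=\lambda_1^2/2$. On $\Mo{g}$, Grothendieck--Riemann--Roch
gives $c_1=13\lambda_1$ and $ch_2=\kappa_2/2$ for $\pi_*\omega_\pi^{\otimes2}$,
so $\mu=169\lambda_2-\kappa_2/2$. Thus $\lambda_2$ and $\kappa_2/2$ belong to
$H^4(E)$ modulo torsion.

They form a basis of it. Let $x:S^2\to E$ generate $\pi_2$, and use the loop
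product to get a map $S^2\times S^2\to E$. An integral class
$u\lambda_2+v\kappa_2/2$, with $u,v\in\Q$, takes the value $u$ on this cycle.
So $u$ is an integer, and then so is $v$, by \cite{GMT}. Consequently the
interior classes form a basis of $\Lambda$ modulo torsion.

The group $H_3(E)$ is the quotient of $\pi_3$ by the composite of $x$ with the
Hopf map. This composite is killed by $2$, because $E$ is an infinite loop
space. It is nonzero, since otherwise $x$ would extend to $\mathbb{CP}^2$, where
$\lambda_1^2/2$ is not integral. So $H_3(E)$, and with it the torsion of
$\Lambda$, is $\Z/12$ (compare \cite{Eb}).

{\it The boundary.} Let $\partial$ be the boundary of $X$, and $\partial^\circ$
the locus of one-nodal curves. We have an exact sequence
\begin{equation}\label{openclosed}
0\to H^4_\partial(X)\to H^4(X)\to\Lambda.
\end{equation}
By (K2) and Lemma \ref{general}(c), $H^4_\partial(X)$ is generated by cycles.
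By (K1), $\Pic\partial^\circ$ embeds in $H^2(\partial^\circ)$. So (\ref{gysin})
becomes
$$
0\to F\to H^4_\partial(X)\to\Pic\partial^\circ\to 0,
$$
where $F$ is the cokernel of the residue map.

Only the genus $0$ factors contribute to $H^1(\partial^\circ,\Z)$, and their
residues are Keel's relations \cite{Ke} among rational chains. Each rational
chain comes from a unique boundary divisor of a unique $\Mb{0,A\cup\{s\}}$.
Hence $F$ is freely generated by the essential pure boundary classes, the
$\delta_{H(0,A)}$ and the $\delta_{H(1,A)}$.

If a component of $\partial^\circ$ has trivial $\Aut\Gamma$, its Picard group is
the sum of those of its two factors. If $\Aut\Gamma=\Z/2$, all the vertices have
genus at least $3$. The Picard group is then the sum of
$\langle\varepsilon\rangle=\Z/2$ and the free group on $\lambda_1$,
$\psi_s+\psi_t$ and the $\psi_i$.

By (K1), $H^4_\partial(X)$ is therefore obtained from $F$ by adjoining the
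essential mixed classes, $\eta_{irr}$ and, in the exceptional case, $\eta$. The
relations are $2\eta_{irr}=2\eta=0$ and
\begin{align*}
12\,\lambda_1(v)|\delta_{1,A}&=\delta_{H(0,A)},\\
10\,\lambda_1(v)|\delta_{2,A}&=\delta_{H(1,A)}+\text{classes of trees},
\end{align*}
where $v$ is the vertex of genus $1$ or $2$. These eliminate $\delta_{H(0,A)}$
and $\delta_{H(1,A)}$. So $H^4_\partial(X)$ is the direct sum of the free group
on the essential boundary classes, a group $\Z/2$ generated by $\eta_{irr}$ and,
in the exceptional case, another generated by $\eta$.

{\it Conclusion.} By (\ref{openclosed}), the torsion of $H^4(X)$ has order at
most $24$, or at most $48$ in the exceptional case, where $\eta\neq0$. By (K3)
and Lemma \ref{tails}, $\tau^*$ maps it onto $\Z/24$ and kills $\eta$. This
proves (B), and shows that the torsion is generated by $c$ and $\eta$. Since the
bound is attained, the torsion of $H^4(X)$ surjects onto that of $\Lambda$. Now
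Theorem \ref{basis} and (A) follow from (\ref{openclosed}).
\end{proof}

\begin{proposition}\label{markings}
Let $g\geq 1$ and $|P|\geq 5$. If (A) and (B) hold in genus $g$ with $|P|-1$
markings, then they hold for $(g,P)$.
\end{proposition}

\begin{proof}
Fix $o\in P$ and put $Q=P\setminus\{o\}$. Let $\mathcal{B}\subset\Mb{g,\{o\}}$
be the locus of irreducible curves, and $f:\mathcal{C}\to\mathcal{B}$ the smooth
locus of the universal curve. Let $\mathcal{F}=\mathcal{C}^Q$ be the fiber
power, and $\mathcal{F}_i\subset\mathcal{F}$ the locus $p_i=p_o$.

Let $\mathcal{N}\subset X$ be the open substack of curves consisting of an
irreducible curve of arithmetic genus $g$ with rational trees attached.
Contracting the trees gives $b:\mathcal{N}\to\mathcal{F}$. This is the relative
Fulton--MacPherson construction (\cite{FuM}, \cite{Li}). It is a sequence of
blow-ups with smooth centers, each of which is itself an iterated blow-up of a
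smaller fiber power of $\mathcal{C}$. By Lemma \ref{separating}(a) the centers
are simply connected.

The blow-up formula now has two consequences. First, $b^*$ is an isomorphism on
$H^3(-,\QZ)$. Second, by (K2) and Lemma \ref{general}(a) applied to the centers,
each $\alpha\in H^4(X)$ satisfies
\begin{equation}\label{blowup}
\alpha|_{\mathcal{N}}=b^*\beta+\text{an algebraic class}
\end{equation}
for some $\beta\in H^4(\mathcal{F})$.

The divisorial components of $X\setminus\mathcal{N}$ are the $\Delta_{a,A}$ with
$0<a<g$. By Lemmas \ref{separating} and \ref{general}(c),
$H^3_{X\setminus\mathcal{N}}(X,\QZ)=0$ and $H^4_{X\setminus\mathcal{N}}(X)$ is
generated by cycles. So it is enough to argue on $\mathcal{N}$.

Let $e_i:\mathcal{F}\to\mathcal{F}$ replace $p_i$ by $p_o$, and put
$\Pi=\prod_{i\in Q}(1-e_i^*)$. We claim that $\Pi H^3(\mathcal{F},\QZ)=0$ and
that $\Pi H^4(\mathcal{F})$ is algebraic.

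The stalks of $Rf_!\Z[2]$ compute the homology of the fibers of $f$, which are
connected. Hence the section $p_o$ splits this complex as $\Z\oplus K$, with $K$
in degrees at most $-1$. Since $f$ is smooth, Verdier duality and the K\"unneth
formula give
$$
\Pi H^j(\mathcal{F},R)=\mathrm{Hom}(K^{\otimes Q},R[j]).
$$
This vanishes for $j<|Q|$, which leaves only the case $j=|Q|=4$ and $R=\Z$. A
class is then a sheaf homomorphism to the constant sheaf, and is determined by
its value at one smooth curve $C$. That value is an $Sp_{2g}(\Z)$-invariant
element of $H^1(C)^{\otimes 4}$.

Let $q$ be the intersection form. By Weyl's theorem, such an invariant is a
rational combination of $q_{12}q_{34}$, $q_{13}q_{24}$ and $q_{14}q_{23}$, and
the first two suffice if $g=1$. For $g\geq2$ the coefficients are its values on
$a_1\otimes b_1\otimes a_2\otimes b_2$ and on permutations of this tensor, where
$a_i,b_i$ is a symplectic basis. For $g=1$ they are its values on
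$a_1\otimes b_1\otimes a_1\otimes b_1$ and
$a_1\otimes a_1\otimes b_1\otimes b_1$. So they are integers. Up to sign, the
three forms are obtained by applying $\Pi$ to products of two diagonals. This
proves the claim.

Let $\sigma_i:\Mb{g,P\setminus\{i\}}\to X$ be the section that places $p_i$ at
$p_o$. Over $\mathcal{F}$ it covers the inclusion of $\mathcal{F}_i$. By
hypothesis $\sigma_i^*\alpha$ is algebraic. Pulling back (\ref{blowup}) by
$\sigma_i$ and pushing forward to $\mathcal{F}_i$, we see that
$\beta|_{\mathcal{F}_i}$ is algebraic for each $i$. Hence $(1-\Pi)\beta$ is
algebraic. By the claim so is $\Pi\beta$, and (A) follows.

Finally, let $a\in H^3(X,\QZ)$ satisfy $\tau^*a=0$, and write
$a|_{\mathcal{N}}=b^*a'$. By hypothesis $\sigma_i^*a=0$, so $a'$ vanishes on
every $\mathcal{F}_i$. Thus $a'=\Pi a'=0$, which proves (B).
\end{proof}

\section{The cases of low genus}\label{low}

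In this section $1\leq g\leq 5$ and $|P|\leq 4$.

\begin{definition}
A {\bf model} for $X$ is a smooth connected stack $Y$, together with an open
substack $U$ that is identified with an open substack of $X$, such that the
following conditions hold.
\begin{enumerate}
\item[(M1)] $Y$ is saturated, $H^3(Y,\QZ)=0$, and $\Pic Y\otimes\QZ$ surjects
onto $H^2(Y,\QZ)$.

\item[(M2)] $Y\setminus U$ has codimension at least two. At a general point of
each of its codimension two components, either
\begin{enumerate}
\item[(i)] $g\geq 2$ and the map $U\to\Mb{g}$ extends, or
\item[(ii)] the universal pointed curve extends flatly, and the new fiber has
an ordinary cusp as its only singularity and distinct smooth markings.
\end{enumerate}

\item[(M3)] $D=X\setminus U$ contains every $\Delta_{a,A}$ with $0<a<g$. Each
divisorial component of $D$ not contained in $S$ meets the smooth locus of $D_1$
in a simply connected substack.
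\end{enumerate}
\end{definition}

Condition (M1) holds whenever $H^*(Y)$ is torsion-free and generated by Chern
classes.

\begin{proposition}\label{model}
If $X$ has a model, then (A) and (B) hold.
\end{proposition}

\begin{proof}
By Lemma \ref{general}(b), $U$ is saturated. By (K2), every class in $H^4(X)$ is
then the sum of an algebraic class and a class coming from $H^4_D(X)$. Since
$H^3(Y,\Q)=0$, the group $H^3(U,\Q)$ embeds in $H^4_{Y\setminus U}(Y,\Q)$, so it
has type $(2,2)$. Lemma \ref{general}(c) now gives (A).

Let $a\in H^3(X,\QZ)$ satisfy $\tau^*a=0$. By (M1), $a|_U$ is determined by its
values on small $3$-spheres linking the codimension two components of
$Y\setminus U$. Such a sphere bounds a ball $B$ in a transverse algebraic
surface, taken in a smooth atlas of $Y$. We show that all these values vanish.

In case (i), the map $B\setminus\{0\}\to X$ lifts a morphism $B\to\Mb{g}$.
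Since $X\to\Mb{g}$ is representable and projective, the lift extends to a
blow-up of $B$. So the sphere bounds in $X$.

In case (ii), the family over $B$ is induced from the versal deformation of the
pointed cuspidal curve. The base of that deformation is a product of balls
$B'\times B''$, where $(u,v)\in B'$ deforms the cusp to $y^2=x^3+ux+v$. It
suffices to show that $a$ vanishes on $B'\setminus\{0\}$.

The map $B'\setminus\{0\}\to X$ extends to the stack-theoretic blow-up of $B'$
with weights $4$ and $6$. This is the usual stable reduction of a cusp
\cite{HH}: put $(u,v)=(z^4u',z^6v')$, and blow up $(x,y,z)$ with weights
$(2,3,1)$. On $z=0$ one obtains the normalization of the cuspidal curve with the
tail $y^2=x^3+u'x+v'$ attached, and one stabilizes if $X=\Mb{1,1}$. The blow-up
of $B'$ retracts onto its exceptional divisor, which is $\Mb{1,1}$ and maps to
$X$ by $\tau$. So $a$ vanishes on it.

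Hence $a|_U=0$, and $a$ comes from $H^3_D(X,\QZ)$. By (M3), the corresponding
characters vanish on the divisors not contained in $S$. So $a$ comes from
$H^3_S(X,\QZ)$, and it is $0$ or $\eta$ by Lemma \ref{separating}(b).

Finally, by (M1) the group $H^2(X,\QZ)$ surjects onto $H^2(U,\QZ)=H^2(Y,\QZ)$.
So $H^3_D(X,\QZ)$ injects into $H^3(X,\QZ)$. In the exceptional case $D$ contains
$\Delta_{g/2,\emptyset}$, and therefore $\eta\neq 0$.
\end{proof}

We now construct a model in each genus.

\subsection{Genus $1$}

Let $Y$ be the stack of reduced connected curves of arithmetic genus $1$, with
distinct smooth markings, such that $h^0(\cO(p_i))=1$ for all $i$ and
$\cO(\sum p_i)$ is ample. For $|P|\leq 4$, Lekili and Polishchuk \cite{LP} show
that
$$
Y\cong[\mathbb{A}^{|P|+1}/\mathbb{G}_m],
$$
so (M1) holds. The nodal curves in $Y$ form $U=\Mns{1,P}$, so $D=S$ and (M3)
holds. Each of the other curves has a single singular point, an elliptic
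$m$-fold point with $1\leq m\leq |P|$, and these occur in codimension $m+1$
(\cite{LP}, \cite{Sm}). The case $m=1$ is the cusp, so (M2) holds.

\subsection{Genus $2$}

Consider the $GL_2$-equivariant bundle $L=\cO(1)\otimes\omega^{-1}$ on $\PP^1$,
which has degree $3$. The stack $\Mns{2}$ is the quotient by $GL_2$ of the space
of double covers $y^2=f$, where $f\in H^0(L^2)$ has at most double roots
(\cite{Vi}, \cite{La}). For $(x_i)\in(\PP^1)^P$ let $\mathbf{x}$ be the divisor
$\sum x_i$, and set
$$
Y=\bigl[\{(x_i,h,f): h\in H^0(L|_{\mathbf{x}}),\ f\in H^0(L^2),\
f|_{\mathbf{x}}=h^2\}/GL_2\bigr].
$$
This is an affine bundle over a vector bundle over $[(\PP^1)^P/GL_2]$, so (M1)
holds.

Put $p_i=(x_i,h(x_i))$. The loci $\{x_i=x_j,\ h(x_i)=0\}$ are irreducible of
codimension two, and their general curve has one node. Away from them, $h$ is
uniquely determined by $f$ and the $p_i$. So their complement parametrizes the
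curves $y^2=f$ with points $p_i$, no two of which are exchanged by the
involution.

Let $U$ be the open part of this complement where $f$ has at most double roots,
the $p_i$ are smooth points, and at most one pair of them coincides. It is open
in $X$. Sextics with a triple root have codimension two, and the general one
defines a curve with one cusp. The other codimension two components of
$Y\setminus U$ are of type (i). So (M2) holds.

The divisorial components of $D$ are the $\Delta_{1,A}$, the $\Delta_{0,A}$ with
$|A|\geq 3$, and the closures $B_{ij}$ of the loci where $p_j$ is conjugate to
$p_i$. In the substack $U$ for the markings $P\setminus\{j\}$, consider the locus
where $x_k\neq x_i$ for all $k\neq i$. Up to codimension two it is an iterated
affine bundle over $[\PP^1/GL_2]$, so it is simply connected. Adding the
conjugate of $p_i$ identifies it with a smooth open substack of $B_{ij}$ that
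meets no other component of $D_1$. This gives (M3).

\subsection{Genus $3$, $4$ and $5$}

On $\PP=\PP^{g-1}$, let $\mathcal{E}$ be respectively $\cO(4)$,
$\cO(2)\oplus\cO(3)$ and $\cO(2)^{\oplus 3}$, and put $W=H^0(\mathcal{E})$. Let
$G\subset GL_g\ltimes\Aut\mathcal{E}$ be the subgroup that preserves an
isomorphism $\omega_\PP\otimes\det\mathcal{E}\cong\cO(1)$. By adjunction, the
part of $[W/G]$ where the equations define a curve is the stack of canonical
curves that are complete intersections.

Let $\Omega\subset\PP^P$ be the set of tuples of distinct points, with no four
collinear if $g\geq 4$. Such tuples impose independent conditions on each
summand of $\mathcal{E}$. Hence
$$
Y=\bigl[\{(f,p_i)\in W\times\Omega: f(p_i)=0\text{ for all }i\}/G\bigr]
$$
is a vector bundle over $[\Omega/G]$. Let $U$ be the locus where $f$ defines a
nodal curve that is smooth at the $p_i$. It is open in $X$.

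\medskip
{\it Condition (M1).} The group $G$ is homotopy equivalent to the subgroup of
$GL_g\times H$ on which the two determinants agree, where $H$ is respectively
$\mathbb{G}_m$, $\mathbb{G}_m^2$ and $GL_3$. So the cohomology of $BG$, and hence
that of $[\PP^P/G]$, is torsion-free and generated by Chern classes.

For $g=4,5$ the complement of $\Omega$ has codimension at least three, and (M1)
follows. For $g=3$ we remove the diagonals, which have codimension two. Their
classes are linearly independent modulo every prime, because the diagonal
$p_i=p_j$ is the only one involving the product of the $i$-th and $j$-th
hyperplane classes, and it does so with coefficient $1$. Thus $H^3(Y,\QZ)=0$.
The rest of (M1) follows from Lemma \ref{general}(b) and from the fact that
$H^2$ is unchanged.

\medskip
{\it Condition (M2).} We first discard the equations whose zero scheme is not a
curve. For $g=3$ this means $f=0$, and for $g=4$ it imposes at least $10$
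conditions. For $g=5$ it imposes at least $9$: a threefold or a non-planar
surface imposes at least $9$ conditions on quadrics, and triples of quadrics
through a plane have codimension $18-6=12$. Over a two-dimensional zero scheme
the markings gain at most $4$ parameters. Larger zero schemes occur in
codimension at least $26$, and there the markings gain at most $12$ parameters.
So all these loci have codimension at least three in $Y$.

Over the remaining equations, the markings vary in at most $|P|$ dimensions.
Since $W$ surjects onto $2$-jets at every point, the pairs consisting of a curve
and a singular point other than a node have dimension at most $\dim W-2$.
Non-reduced curves therefore have codimension at least three. At a reduced curve
the family is versal for all the singularities together. Hence, outside
codimension three, the curve either is nodal or has a single ordinary cusp as its
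only singularity, and the second case has codimension two. A marking lies at a
node only in codimension two. This proves (M2).

\medskip
{\it Condition (M3).} The substack $U$ meets $\Delta_{irr}$ and misses $S$. So
$D_1=S$ for $g=4$. For $g=3,5$ there is one more component $D'$, the hyperelliptic
or the trigonal divisor.

For $g=3$ let $\Sigma=\PP^1\times\PP^1$ and $L=\cO(2,4)$. For $g=5$ let $\Sigma$
be the plane blown up at a point, with line class $\ell$ and exceptional curve
$e$, and let $L=\cO(5\ell-2e)$. Up to four distinct points impose independent
conditions on $L$, unless four of them lie on a curve on which $L$ has degree
$2$. Let $V$ be the variety of sections of $L$ defining an irreducible nodal
curve, together with distinct smooth points $p_i$ on it that impose independent
conditions. Then $V$ is the complement of a locus of codimension at least two in
a vector bundle, whose base is the complement of such a locus in $\Sigma^P$.
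So $V$ is simply connected.

The map $V\to D'$ is dominant, with connected general fibers. Indeed, the
embeddings of a hyperelliptic curve $C$ of genus $3$ form a nonempty open subset
of a $PGL_2\times PGL_2$-bundle over $\Pic^4(C)\setminus\{\omega_C\}$. Those of a
trigonal curve of genus $5$ form one orbit of the connected group $\Aut\Sigma$.
The image of $V$ misses $S$. So (M3) will follow once we know that $D'$ is smooth
along this image, and for this we may forget the markings.

For $g=3$, the stack of stable hyperelliptic curves is smooth \cite{ACG}. For
$g=5$, the adjoint system $|2\ell-e|$ embeds $\Sigma$ as a cubic scroll. Since
$2(2\ell-e)-(5\ell-2e)=-\ell$, the scroll is cut out by the quadrics through the
canonical curve, also in families. So the smooth stack of pairs consisting of a
smooth scroll and such a curve immerses in $\Mb{5}$.

Suppose that smooth trigonal curves converge to the curve $C$ of one of these
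pairs. Any limit of their scrolls is contained in the scroll of $C$ and has the
same Hilbert polynomial, so the two are equal. Thus $D'$ has no other branch
through $C$, and it is smooth there.

\bigskip
\begin{proof}[Proof of Theorem \ref{main}]
The case $g=0$ is due to Keel \cite{Ke}. For $g\geq 1$, assertions (A) and (B)
hold by Propositions \ref{high}, \ref{markings} and \ref{model} and the models
just constructed. Assertion (A) is the surjectivity of the cycle map.

By Lemma \ref{tails} and (B), the torsion of $H^4(X)$ is generated by $c$ and
$\eta$, and its quotient by $\eta$ is $\Z/24$. The class $12c-\eta_{irr}$ is
killed by $\tau^*$, so it equals $0$ or $\eta$. Multiplying by $2$ gives
$24c=0$. Hence the torsion is $\langle c\rangle\oplus\langle\eta\rangle$, with
$c$ of order $24$.

Both $c$ and $\eta$ are torsion in $CH^2(X)$, so the cycle map is surjective on
torsion subgroups. By the Merkurjev--Suslin theorem, the torsion of $CH^2$ of a
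smooth complex variety is a subquotient of $H^3(-,\QZ)$ (\cite{MS}, \cite{CSS}).
Here $H^3(X,\QZ)$ is the torsion of $H^4(X)$, which is finite. Comparing orders,
we find that the surjection is an isomorphism.
\end{proof}

\section{Relations with the Chow group}

\begin{corollary}
For $g\geq 1$, the group $H_3(\Mb{g,P},\Z)$ is $\Z/24\oplus\Z/2$ in the
exceptional case, and $\Z/24$ otherwise. For all $g$ and $P$ there is a splitting
$$
CH^2(\Mb{g,P})\cong H^4(\Mb{g,P},\Z)\oplus CH^2_{hom},
$$
where the group $CH^2_{hom}$ of homologically trivial cycles is torsion-free. If
$g\geq 3$ and $2g+|P|\leq 14$, the integral cycle map is an isomorphism.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{main} by universal coefficients,
since $H_3$ is finite. For the second, lift the torsion by Theorem \ref{main},
and lift a basis of a free complement arbitrarily. The kernel is torsion-free
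because the cycle map is injective on torsion. In the last range the rational
cycle map is an isomorphism \cite{CL}, so the torsion-free kernel vanishes.
\end{proof}

We do not know whether $CH^2_{hom}$ vanishes for all $g$ and $P$. By the
Corollary, this is now a question about rational coefficients only.

\end{document}
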